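# Complete asymptotics of the eigenvalues of a plane domain under an arbitrary subanalytic degeneration

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a plane domain that depends subanalytically, for instance semialgebraically, on a small parameter $\varepsilon$ and degenerates in any way as $\varepsilon\to0$. We prove that every Neumann eigenvalue of the Laplacian has a complete asymptotic expansion in real powers of $\varepsilon$, whose coefficients are convergent Puiseux series in $1/|\ln\varepsilon|$. Nothing is assumed about the number of scales, the singularities of the boundary or the multiplicity of the limit. The same holds for Dirichlet and mixed conditions, unless the eigenvalue tends to infinity when the diameter is normalized.

Bibliography: 16 titles.

## Introduction

Gadyl'shin and Il'in [1] found the complete expansion of a simple Neumann eigenvalue in a plane domain with a slit of width $\varepsilon$ and exactly parabolic ends. They remarked that powers of $\ln\varepsilon$ enter once the ends are only approximately parabolic, as they had shown for the Dirichlet condition in [2]. Expansions of this kind are known for small holes, rounded corners and thin ligaments [3]–[5], neighbourhoods of graphs [6], small windows [7] and many other geometries; see [8] for the approach by blow-ups. In each case one fixes the geometry, guesses the scales and the form of the series, and then matches and justifies the expansions. The question behind this work is whether an expansion always exists.

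We show that for the Neumann problem in the plane it does, provided the family of domains is subanalytic. The result is a spectral counterpart of the theorem of Lion and Rolin on volumes of subanalytic families [9]. Related general results concern harmonic functions near a corner of a fixed semianalytic domain [10] and the small eigenvalues of degenerating Riemann surfaces [11].

The proof needs no ansatz for the eigenvalue. We cut any subanalytic family into finitely many standard cells and treat each cell by versions of the classical matching and boundary layer constructions [3], [4]. This reduces the problem to a finite matrix. A second use of subanalytic geometry then yields the expansion.

## 1. Setting of the problem and the main theorem

*Subanalytic* means globally subanalytic. This class contains all semialgebraic sets, and all sets defined in a closed box by finitely many inequalities between functions analytic near that box. A family of sets $A_\varepsilon\subset\mathbb R^2$, $0<\varepsilon<\varepsilon_0$, is subanalytic if $\{(z,\varepsilon):z\in A_\varepsilon\}$ is.

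Let $\Omega_\varepsilon$ be a subanalytic family of bounded connected open sets, and let $D_\varepsilon\subset\partial\Omega_\varepsilon$ be a subanalytic family. The boundary consists of finitely many analytic arcs and points; cusps and two-sided cuts are allowed. Let $V_\varepsilon$ consist of the functions in $H^1(\Omega_\varepsilon)$ with zero trace on the arcs of $D_\varepsilon$. We denote by $\lambda_1(\varepsilon)\le\lambda_2(\varepsilon)\le\dots$ the min-max values of $\int|\nabla u|^2/\int|u|^2$ on $V_\varepsilon$. The case $D_\varepsilon=\emptyset$ is the Neumann problem.

Put $\ell=1/|\ln\varepsilon|$. A *convergent Puiseux series* is a series $\sum_{i\ge i_0}a_i\ell^{i/n}$, $i_0\in\mathbb Z$, which converges for small $\ell>0$.

**Theorem 1.1.** *There are numbers $\theta_1,\dots,\theta_m\in(0,2\pi]$, depending only on the two families, such that the following holds with*
$$\mathbb A=\mathbb Q+\mathbb Q\frac{\pi}{\theta_1}+\dots+\mathbb Q\frac{\pi}{\theta_m}.$$

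*a) Suppose that*
$$\liminf_{\varepsilon\to0}\ \lambda_k(\varepsilon)\,(\operatorname{diam}\Omega_\varepsilon)^2<\infty.\tag{1.1}$$
*Then there are exponents $\alpha_0<\alpha_1<\dots$ in $\mathbb A$, finite in number or tending to $+\infty$, and convergent Puiseux series $c_j$, such that for every $N$*
$$\lambda_k(\varepsilon)=\sum_{\alpha_j\le N}\varepsilon^{\alpha_j}c_j(\ell)+o(\varepsilon^N).\tag{1.2}$$

*b) For the Neumann problem (1.1) holds for every $k$, and for $k\ge2$ the series in (1.2) is not zero.*

The $\theta_i$ are the limiting angles of the sectors seen between consecutive scales of the domain. Condition (1.1) also holds for all $k$ and any $D_\varepsilon$ if $\Omega_\varepsilon$ contains a disc of radius comparable to its diameter.

**Corollary.** *The difference of two eigenvalues satisfying (1.1), for the same family or for different ones, is either $O(\varepsilon^N)$ for all $N$, or asymptotic to $c\,\varepsilon^\alpha|\ln\varepsilon|^\beta$ with $c\ne0$ and $\beta\in\mathbb Q$.*

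For example, the theorem applies to a slit $\varepsilon g_-(z_1)\le z_2\le\varepsilon g_+(z_1)$ with arbitrary bounded subanalytic profiles in a fixed subanalytic domain. The ends may be blunt, sharp or approximately parabolic, and the limiting eigenvalue may be multiple.

Section 2 collects facts on subanalytic functions. In Section 3 the domain is cut into cells, and in Section 4 tiny neighbourhoods of its singular points are removed. Sections 5–7 give the expansion of the Dirichlet-to-Neumann form of a cell. The theorem is proved in Section 8, and Section 9 discusses its hypotheses. The letters $c,C,\gamma$ denote positive constants, and $\varepsilon$ is always sufficiently small.

## 2. Subanalytic functions

We use cell decomposition and the stability of the subanalytic class under first-order definitions [12]. A subanalytic function of $\varepsilon$ is a convergent Puiseux series near zero. If it is not zero, its modulus is $\asymp\varepsilon^b$ for a rational $b$, its *order*.

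**Preparation theorem** ([13], [14]). *Let $f(v,\xi)$ be subanalytic on $\mathbb R^d\times\mathbb R$. The space splits into finitely many subanalytic graphs $\xi=a_0(v)$ and bands $a_-(v)<\xi<a_+(v)$ over subanalytic bases, possibly with $a_\pm=\pm\infty$, such that on each band*
$$f=a(v)\,|\xi-\zeta(v)|^{e}\,U\big(b_1(v)|\xi-\zeta(v)|^{e_1},\dots,b_r(v)|\xi-\zeta(v)|^{e_r}\big).\tag{2.1}$$
*Here $a,b_i,\zeta$ are subanalytic, the graph of the centre $\zeta$ misses the band, and the exponents are rational. The arguments of $U$ are bounded, and $U$ is analytic and positive near the closure of their range.*

Call a function *normal* if it is a monomial with integer exponents times a function analytic and nonzero at the origin. An analytic function divided by a monomial is analytic if it is bounded for small positive values of the variables. In particular, an analytic function comparable to a monomial is normal.

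**Lemma 2.1.** *If $F$ is subanalytic and $\alpha_i\in\mathbb A$, then $F(\varepsilon^{\alpha_1},\dots,\varepsilon^{\alpha_r},\ell)$ has an expansion of the form (1.2).*

*Proof.* We may assume that the $\alpha_i$ form a basis of $\mathbb A$ over $\mathbb Q$. Then every nontrivial monomial in the arguments, with rational exponents, tends to $0$ or $\infty$. Call a germ *reduced* if it is zero or equals $\mu_0U(\mu_1,\dots,\mu_n)$, where the $\mu_i$ are such monomials (possibly $\mu_0=1$), $\mu_1,\dots,\mu_n\to0$, and $U$ is analytic with $U(0)\neq0$.

We show by induction on the number of arguments that $F$ is reduced. Let $\xi$ be the last argument and $v$ the others. All subanalytic functions $a(v)$ are reduced, including the indicators of the bases. Moreover $\xi-a(v)$ is reduced and nonzero, because $|a(v)|/\xi$ tends to $0$ or $\infty$. So the point $(v,\xi)$ eventually stays in one band, and (2.1) shows that $F$ is reduced.

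It remains to expand $U$ by Taylor's formula in those $\mu_i$ that contain a positive power of $\varepsilon$. The other $\mu_i$ are positive rational powers of $\ell$. ∎

## 3. Cutting the domain into cells

After a translation and a dilation by a rational power of $\varepsilon$, we may assume that $\Omega_\varepsilon$ lies in a fixed disc and has diameter $\asymp1$. We may also replace $\varepsilon$ by a power of it. Put
$$Q(u,\varphi)=\int(\nabla u\cdot\nabla\varphi-\lambda u\varphi).$$

Let $\Sigma$ be $[0,1]$ or $\mathbb R/\mathbb Z$. A *long cell* is a part of the domain with coordinates $(t,s)\in[0,T]\times\Sigma$ in which
$$Q(u,\varphi)=\iint w\,\big(\mathbf a\nabla_wu\cdot\nabla_w\varphi-\lambda\rho\, u\varphi\big)\,ds\,dt,\qquad\nabla_wu=(u_t,\,u_s/w),\tag{3.1}$$
with a bounded, uniformly positive definite symmetric matrix $\mathbf a$. Its *ends* are $t=0$ and $t=T$. Each of its *sides* $s=0,1$ carries a single boundary condition. We use two kinds of long cells and one further kind of cell.

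* **Necks.** Here
$$x=\delta e^{-t},\qquad y=\delta e^{t-T},\qquad xy=\varepsilon,\qquad w=x^py^q,$$
with integers $p,q\ge0$ and a small constant $\delta$. The coefficients $\mathbf a,\rho$ are functions of $(x,y,s)$, independent of $\delta$, smooth in $s$ and holomorphic for $|x|,|y|\le2\delta$, with $\rho(0,y,s)=0$. The neck is *conical* if $p=q=0$. In that case $\mathbf a(0,0,s)=\operatorname{diag}(\theta/n,n/\theta)$ with an integer $n\geq1$ and an angle $\theta$.
* **Channels.** Here $T$ is a constant, $w=\varepsilon^q$ with an integer $q\ge1$, and $\mathbf a,\rho$ are smooth in $(t,s,\varepsilon)$ up to $\varepsilon=0$.
* **Cores.** A core is parametrized by a fixed compact surface with corners and a fixed Dirichlet boundary. On it $Q=\int(\mathbf a\nabla u\cdot\nabla\varphi-\lambda\rho u\varphi)$, with coefficients smooth and $\mathbf a$ positive definite up to $\varepsilon=0$.

Channels and nonconical necks are called *thin*; for them $\Sigma=[0,1]$.

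**Proposition 3.1.** *There are finitely many points $P(\varepsilon)$ and integers $b=b(P)\ge0$ with the following properties.*

*a) For small $r_0$, each component of $\Omega_\varepsilon\cap\{0<|z-P|<r_0\varepsilon^b\}$, called a tip, has coordinates $t=\ln(r_0\varepsilon^b/|z-P|)>0$ and $s\in\Sigma$ in which (3.1) holds with $w\asymp\varepsilon^qe^{-pt}$, $p,q\ge0$, and $\rho\le Ce^{-2t}$.*

*b) Let $\Omega^M_\varepsilon$ be $\Omega_\varepsilon$ without the discs $|z-P|\le\delta^{-M}\varepsilon^{b+M}$. For arbitrarily large integers $M$ and all small $\delta$, it is a finite union of cores, necks and channels, glued along ends of long cells. The coordinate $s$ on an end agrees, up to reversal, with that of the adjacent long cell, or with a fixed parameter on the boundary of the adjacent core. The channels can be taken arbitrarily short. The angles $\theta$ of the conical necks do not depend on $M$ or $\delta$.*

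These angles are the $\theta_i$ of Theorem 1.1.

*Proof. Step 1: special points.* Split $\partial\Omega_\varepsilon$ into finitely many points and disjoint open arcs $\Gamma_j$. We arrange that each arc is contained in $D_\varepsilon$ or disjoint from it, and is the graph of a function $f_j(\xi,\varepsilon)$ with $|\partial_\xi f_j|\le1$ over an interval of one coordinate axis. For $i\ne j$ let $d_{ji}(\xi,\varepsilon)$ be the distance to $\Gamma_i$ from the point of $\Gamma_j$ over $\xi$. It does not vanish on any interval.

Prepare all the $f_j$ and $d_{ji}$ with $v=\varepsilon$. Let $Z_j$ be the finite set of functions of $\varepsilon$ consisting of their centres, the edges of their bands, and the endpoints of the interval of $f_j$. Extend $f_j$ continuously by constants to the whole axis. Let $\mathcal P$ consist of the points of the splitting and, for each $j$, the points of the extended graph lying over $Z_j$.

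Let $n_1$ be a common denominator of the exponents in (2.1). Replacing $\varepsilon$ by a power, we make all these functions of $\varepsilon$, and the distances used below, Laurent series in $\varepsilon^{n_1}$. We take $M$ divisible by $n_1$.

*Step 2: scales.* To each bounded $P\in\mathcal P$ attach a list of exponents. It consists of $0$ and the positive orders of the nonzero distances from $P$ to the points of $\mathcal P$ and to the arcs.

Start with a large disc, the class of all bounded points, and the exponent $b=0$. Given a class and its exponent $b$, split it into subclasses of points at mutual distance $o(\varepsilon^b)$. In a subclass choose a point $P$ whose next exponent $b'>b$ is least. By the triangle inequality, the subclass has diameter $O(\varepsilon^{b'})$, and $b'$ is the next exponent of all its points. Cut out the annulus
$$\delta^{-n}\varepsilon^{b'}\le r=|z-P|\le\delta^n\varepsilon^b,\qquad n=b'-b,\tag{3.2}$$
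and continue inside it with the subclass and the exponent $b'$. If there is no next exponent, the subclass is a single point. We then put $b(P)=b$ and $b'=b+M$, cut out (3.2), and delete the inner disc.

In either case, the distance from $P$ to any arc or any point of $\mathcal P$ is $O(\varepsilon^{b'})$ or at least $c\varepsilon^b$.

*Step 3: the annuli.* Let $\Gamma_j$ meet (3.2). For small $\delta$ this forces $\operatorname{dist}(P,\Gamma_j)=O(\varepsilon^{b'})$. Write $P=(\xi_0,\eta_0)$ in the axes of $\Gamma_j$. The extended graph is Lipschitz, so for each $\zeta\in Z_j$ the number $|\zeta-\xi_0|$ is $O(\varepsilon^{b'})$ or at least $c\varepsilon^b$.

Put $\xi-\xi_0=\pm\varepsilon^bX^n$ and $XY=\varepsilon$. For either sign and all small $X,Y>0$, the point $\xi$ lies either outside the interval of $f_j$, or in a single band of each preparation. In the latter case, for each centre $\zeta$,
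$$\xi-\zeta=\pm\varepsilon^bX^n\big(1+Y^ng(\varepsilon)\big)\quad\text{or}\quad\xi-\zeta=(\xi_0-\zeta)\big(1+X^ng(\varepsilon)\big),$$
with $g$ analytic. By (2.1), each $d_{ji}$ is normal in $(X,Y)$, and $f_j$ is normal or zero. The slope $\sigma=(f_j-\eta_0)/(\xi-\xi_0)$ is bounded, hence analytic. The analytic change of variables
$$x=X(1+\sigma^2)^{1/2n},\qquad y=Y(1+\sigma^2)^{-1/2n}$$
gives $r=\varepsilon^bx^n$ and $xy=\varepsilon$.

Thus the boundary in and near the annulus consists of disjoint branches on which the polar angle is an analytic function $\vartheta(x,y)$. Let $h$ be the angular width of the sector between consecutive branches. If $h(0,0)=0$, these branches belong to different arcs $\Gamma_j,\Gamma_i$, since two branches of one Lipschitz graph have different directions. Then $h\asymp d_{ji}/r$. So in all cases $h$ is normal: $h=wh_0$, with $w=x^py^q$ and $h_0(0,0)>0$.

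Write the polar angle in the sector as $\vartheta+sh$. If there are no branches, take $\vartheta=0$, $h=2\pi$ and $\Sigma=\mathbb R/\mathbb Z$. Then
$$Q(u,u)=\iint\Big[\frac hn\Big(u_t-\frac{\beta u_s}h\Big)^2+\frac nh\,u_s^2-\lambda nr^2hu^2\Big]ds\,dt,\qquad\beta=\vartheta_t+sh_t.$$
Since $\partial_t=y\partial_y-x\partial_x$, the function $\beta$ is analytic and vanishes at $x=y=0$. Hence the sector is a neck.

The same argument with $b'=\infty$, in the variables $(X,\varepsilon)$ with $|\xi-\xi_0|=\varepsilon^bX^{n_1}$, proves a).

*Step 4: the remaining regions.* Each remaining region is a disc with smaller discs removed, all of radii $\asymp\varepsilon^b$. Dilate it by $\varepsilon^{-b}$ about its centre. The circles then depend analytically on $\varepsilon$, and $\mathcal P$ stays at a positive distance from the region.

If $\Gamma_j$ approaches a point of the limiting region, then $Z_j$ stays away from the abscissa of that point. By (2.1), the dilated arc is there an analytic family of graphs up to $\varepsilon=0$, and each dilated $d_{ji}$ is comparable to a power of $\varepsilon$. So two arcs approaching the same point have the same limit nearby, and the gap between them is $\varepsilon^q$ times a positive analytic function, $q\ge1$.

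The limit of the boundary therefore consists of disjoint analytic arcs, each carrying an ordered stack of sheets. They are graphs, so none is closed, and by Step 3 they meet the circles transversally. A component of the domain in the region is of one of two types.

The first type lies between adjacent sheets of a stack. Choose coordinates $(t,\sigma)$ near the limiting arc, smooth in $\varepsilon$, such that the arc is a graph over $t$, and near each circle $t$ is a function of the radius and $\pm\sigma$ is the polar angle. The sheets are $\sigma=\sigma_0(t,\varepsilon)$ and $\sigma=\sigma_0+\varepsilon^qh_0(t,\varepsilon)$, with $h_0>0$. The substitution $\sigma=\sigma_0+s\varepsilon^qh_0$ gives a channel, which may be cut into short ones.

The second type converges to a component of the limiting region cut along the limiting arcs. Count the two sides of an arc separately. The family and its limit then form a compact manifold with corners, and $\varepsilon$ is a submersion on all its lateral faces and edges. By a partition of unity, lift $\partial_\varepsilon$ to a vector field that is tangent to these faces and annihilates $s$ on the circular ones. Its flow exhibits the component as a core. ∎

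## 4. Removal of the tips

On a tip or a long cell, $\|\cdot\|$ is the norm of $L^2(\Sigma)$. Let $\langle u\rangle$ be the mean of $u$ over $\Sigma$ if there is no Dirichlet side, and zero otherwise. In both cases $\|u-\langle u\rangle\|\le\|u_s\|$. For a weight $g(t)$ we shall use the test function
$$\varphi=gu-\int_0^tg'\langle u\rangle\,dt,\qquad\nabla_w\varphi=g\nabla_wu+\big(g'(u-\langle u\rangle),\,0\big).\tag{4.1}$$

Let $\lambda_k^M$ be the eigenvalues of $\Omega^M_\varepsilon$, with the Neumann condition on the new circles.

**Lemma 4.1.** *There are $\gamma,C>0$, independent of $M$, such that for all $k$ and $\Lambda$*
$$\min(\lambda_k,\Lambda)-\min(\lambda_k^M,\Lambda)=O(\varepsilon^{\gamma M-C}).$$

*Proof.* A tip is cut at $T=M|\ln\varepsilon|+O(1)$. Its weight $w$ is comparable to a nonincreasing function. Integrating $u_t$ from $0$ to $t$ therefore gives, for $u$ bounded in $H^1$ of the domain,
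$$w(t)\|u(t)\|^2\le C\varepsilon^{-C}(1+t).\tag{4.2}$$
As $\rho\le Ce^{-2t}$, the part $t>T-1$ carries mass $O(\varepsilon^{M-C})$. Restricting test functions to $\Omega_\varepsilon^M$ proves one of the two required inequalities.

Now let $u$ be a normalized eigenfunction of $\Omega_\varepsilon^M$ with eigenvalue at most $\Lambda$. Test its equation with (4.1), extended by zero, for $g=e^{\gamma t}-1$. By (4.2), the term containing $\lambda$ is $O(\varepsilon^{-C})$. Since $g'=\gamma(g+1)$, the term containing $g'$ can be absorbed when $\gamma$ is small. Hence
$$\iint e^{\gamma t}w|\nabla_wu|^2=O(\varepsilon^{-C}),$$
and the energy of $u$ in $T-1<t<T$ is $O(\varepsilon^{\gamma M-C})$.

On that segment cut $u$ off to the average of $\langle u\rangle$, and continue it by this constant for $t>T$. By the Poincaré inequality, this changes the energy of any normalized combination of the first $k$ eigenfunctions by $O(\varepsilon^{\gamma M-C})$. The min-max principle gives the other inequality. ∎

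## 5. The Dirichlet-to-Neumann form of a long cell

Fix $M$ and $\Lambda\ge1$. From now on $\lambda$ is complex with $|\lambda|<2\Lambda$, and estimates are locally uniform in $\lambda$.

Let $F(\lambda,\varepsilon)$ take values in a Banach space and be holomorphic in $\lambda$. We call it *admissible* if, for every $N$ and every smaller closed disc $K$, it differs on $K$ by $O(\varepsilon^N)$ from a finite sum
$$\sum\varepsilon^\alpha\ell^{-m}F_\alpha(\lambda,\ell),\qquad\alpha\in\mathbb A,\quad m\in\mathbb Z,\tag{5.1}$$
with $F_\alpha$ holomorphic near $K\times\{0\}$. Sums and products of admissible functions are admissible.

**Lemma 5.1.** *Let $F$ be admissible. Then $F^{-1}$ is admissible if either a) $F$ is an operator and $F,F^{-1}$ are $O(1)$, or b) $F$ is a matrix and $F^{-1}=O(\varepsilon^{-C})$.*

*Proof.* In case a), $F=F_0(\lambda,\ell)+O(\varepsilon^\gamma)$ with $F_0$ holomorphic and invertible at $\ell=0$. Use the Neumann series.

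In case b), $|\det F|$ is bounded below by a power of $\varepsilon$. So $\det F=\varepsilon^\alpha\ell^m(h(\lambda)+o(1))$ with $h\not\equiv0$. By Hurwitz's theorem $h$ has no zeros. Apply a) to $\varepsilon^{-\alpha}\ell^{-m}\det F$. ∎

Consider a long cell. All functions on it are understood to vanish on its Dirichlet sides. With $E(u)=\iint w|\nabla_wu|^2$ we have
$$\iint w\rho|u|^2\le\eta E(u)+C\big(\|u(0)\|^2+\|u(T)\|^2\big),\tag{5.2}$$
where $\eta$ is as small as we wish. For a short channel this is clear. In a neck $\rho\le C\delta e^{-t}$, and integration of $u_t$ from the end at which $w$ is larger gives
$$w(t)\|u(t)\|^2\le2(1+t)E(u)+2\|u(0)\|^2+2\|u(T)\|^2 .$$
This proves (5.2) for small $\delta$. We choose $\delta$ and the channels so that $Q$ is coercive with respect to $E$ on functions vanishing at the ends.

Let $H$ be the space of traces on one end of functions in $H^1([0,1]\times\Sigma)$, and let $H^\perp=\{\psi\in H:\langle\psi\rangle=0\}$. The *residual* of $u$ is the functional $Q(u,\cdot)$ on $H^1$-functions vanishing at the ends. Coercivity gives, with norms taken in the coordinates $(t,s)$,
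$$\|u\|_{H^1}\le C\varepsilon^{-C}\big(\|\text{traces of }u\|_{H\oplus H}+\|\text{residual of }u\|\big).\tag{5.3}$$
Each $\psi\in H\oplus H$ is the trace of a unique $u_\psi$ with zero residual. The Dirichlet-to-Neumann form is $\mathcal N(\psi,\psi')=Q(u_\psi,u_{\psi'})$.

Near the end $t=0$ introduce $\tau=\int_0^tdt/w$, and similarly near the other end. Then
$$Q(u,\varphi)=\iint(\mathbf a\nabla u\cdot\nabla\varphi-\lambda\rho w^2u\varphi)\,ds\,d\tau.\tag{5.4}$$
On the two *collars* $0\le\tau\le1$ these coefficients are smooth in $\varepsilon$ up to zero. Let $\mathcal E\psi$ be a fixed extension of $\psi$ supported in the collars. Then
$$\mathcal N(\psi,\psi')=Q(u_\psi,\mathcal E\psi').\tag{5.5}$$
Coercivity, applied to $u_\psi-\mathcal E\psi$, gives $E(u_\psi)\le C\|\psi\|_{H\oplus H}^2$. In particular $\mathcal N=O(1)$.

The next lemma is proved in Sections 6 and 7.

**Lemma 5.2.** *There is $C$ such that for every $N$ there are functions $W(\psi_L,\psi_R,c)$ on the cell with the properties below. They are holomorphic in $\lambda$ and depend linearly and boundedly on $\psi_L,\psi_R\in H^\perp$ and $c\in\mathbb C^2$. The parameter $c$ is absent if there is a Dirichlet side.*

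*a) The residual of $W$ is $O(\varepsilon^N)$.*

*b) The restrictions of $W$ to the collars, as operators into $H^1([0,1]\times\Sigma)$, are admissible and $O(\varepsilon^{-C})$.*

*c) The map sending $(\psi_L,\psi_R)$ to the $H^\perp$-parts of the traces of $W(\psi_L,\psi_R,0)$ is $I+o(1)$.*

*d) If both traces of $u=W(\psi_L,\psi_R,c)$ are constant, then $\|u\|_{H^1}\ge\varepsilon^C|c|$.*

**Proposition 5.3.** *The form $\mathcal N$ is admissible.*

*Proof.* By c) and Lemma 5.1a), we can solve admissibly for $\psi_L,\psi_R$ so as to prescribe the $H^\perp$-parts of the traces. If these parts are zero, the traces are constants $Gc\in\mathbb C^2$, with an admissible matrix $G$. For large $N$, properties a) and d) and estimate (5.3) give $G^{-1}=O(\varepsilon^{-C})$. So $G^{-1}$ is admissible by Lemma 5.1b).

Hence the full trace map $\mathcal T$ of $W$ has an admissible inverse of size $O(\varepsilon^{-C})$. By (5.3), $u_\psi=W\mathcal T^{-1}\psi+O(\varepsilon^{N-C})$, with $C$ independent of $N$. Now use b) and (5.5). ∎

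To construct $W$ we need a problem in the half-strip $[0,\infty)\times\Sigma$. Let
$$Q^0(u,\varphi)=\iint(\mathbf a\nabla u\cdot\nabla\varphi-\lambda\rho^0u\varphi)\,ds\,d\tau,$$
where $\mathbf a$ is bounded and uniformly positive definite, $|\rho^0|\le\eta(1+\tau)^{-2}$, and $\rho^0=O(\tau^{-2-\gamma})$. *Data* $f=(f_0,\mathbf f)$ act on test functions by $\iint(f_0\varphi+\mathbf f\cdot\nabla\varphi)$. We write $Q^0u=f$ if $Q^0(u,\varphi)=f(\varphi)$ for all compactly supported $\varphi$ vanishing at $\tau=0$. Define spaces by the norms
$$\|u\|_{X_m}=\|(1+\tau)^m\nabla u\|_{L^2}+\|(1+\tau)^{m-1}u\|_{L^2},$$
$$\|f\|_{Y_m}=\|(1+\tau)^m\mathbf f\|_{L^2}+\|(1+\tau)^{m+1}f_0\|_{L^2}.$$

**Lemma 5.4.** *Let $\eta$ be small in terms of $\Lambda$ and the bounds for $\mathbf a$. For every $m\ge1$, $f\in Y_m$ and $\psi\in H^\perp$ there is a unique $u\in X_m$ with $Q^0u=f$ and $u-\langle u\rangle=\psi$ at $\tau=0$. The solution operator is bounded and holomorphic in $\lambda$.*

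*Proof.* First let $\lambda=0$. Subtracting an extension of $\psi$, assume $\psi=0$. The Lax–Milgram lemma and Hardy's inequality give a unique solution of finite energy with zero trace.

Test with (4.1) for $g=\min((\tau+\tau_0)^{2m},R)$, where $\tau_0$ is so large that the term with $g'$ is absorbed. We have $\varphi-\langle\varphi\rangle=g(u-\langle u\rangle)$ and $\langle\varphi\rangle'=g\langle u\rangle'$. Therefore
$$\iint f_0\varphi=\iint gf_0(u-\langle u\rangle)+\int g\langle u\rangle'\Big(\int_\tau^\infty\langle f_0\rangle\Big)d\tau .$$
By Hardy's inequality this is at most $C\|f\|_{Y_m}\|g^{1/2}\nabla u\|_{L^2}$. Letting $R\to\infty$ bounds $(1+\tau)^m\nabla u$. Then $\langle u\rangle$ has a limit at infinity, and after subtracting it we get $u\in X_m$, again by Hardy's inequality. A homogeneous solution of finite energy with constant trace is constant, which proves uniqueness.

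For general $\lambda$, the map $u\mapsto(\lambda\rho^0u,0)$ has small norm from $X_1$ to $Y_1$, so a Neumann series solves the problem in $X_1$. The same map sends $X_\mu$ to $Y_{\mu+\gamma}$. Repeated use of the case $\lambda=0$ raises the weight to $m$. ∎

## 6. Matching in a conical neck

Here $w=1$ and $\tau=t$. Let $Q_L$, $Q_R$ and $Q_*$ be the forms obtained by putting $y=0$, $x=0$ and $x=y=0$, respectively, in the coefficients. For small $\delta$, Lemma 5.4 applies to $Q_L$, and to $Q_R$ in the variable $T-t$.

The separated solutions of $Q_*u=0$ have exponential rates that are integer multiples of $\kappa=\pi n/(2\theta)$, for every choice of conditions on the sides. Put $\mathbb G=\{i+j\kappa:i,j=0,1,2,\dots\}$. This subset of $\mathbb A$ has finitely many elements below any bound.

A *profile* is a function on the half-strip which, for every $R$, is a finite sum of expressions $t^je^{-\sigma t}v(s)$ with *rates* $\sigma\ge0$, plus a remainder in $e^{-Rt}H^1$. Here $v\in H^1(\Sigma)$. Profiles of data are defined in the same way with $L^2$. A profile is *decaying* if all its rates are positive.

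A *left term of order $\alpha$* is $\varepsilon^\alpha T^ju(t,s)$, where $u$ is a profile, $\alpha\in\mathbb G$, and $\alpha+\sigma\in\mathbb G$ for all rates $\sigma$ of $u$. *Right terms* have $T-t$ in place of $t$. All the operations below are linear, bounded and holomorphic in $\lambda$. Since $T=1/\ell+2\ln\delta$, the restriction of any term to either collar is admissible. We state two lemmas for left terms; the same proofs apply to right terms.

**Lemma 6.1.** *If $f$ is a left data term of order $\alpha$, then $Q_Lu=f$ has a solution that is a left term of order $\alpha$, decaying if $f$ is. The solution of $Q_Lu=0$ given by Lemma 5.4 is a decaying left term of order zero.*

*Proof.* By separation of variables, the equation $Q_*u=t^je^{-\sigma t}v$ has a solution equal to $e^{-\sigma t}$ times a polynomial in $t$. The coefficients of $Q_L-Q_*$ are convergent series in $e^{-t}$ without constant term. Subtracting such solutions with $\sigma=0$, we may therefore assume that $f$ is decaying.

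Take $u$ from Lemma 5.4 and write $Q_*u=f-(Q_L-Q_*)u$. Suppose the right side has an expansion with remainder in $e^{-Rt}L^2$, where $R>0$ is not a multiple of $\kappa$. Then separation of variables gives an expansion of $u$ with remainder in $e^{-Rt}H^1$, in which the new rates are positive multiples of $\kappa$ (cf. [15]). This improves the remainder of the right side by a factor $e^{-t}$. Start from $u\in H^1$ and iterate. ∎

**Lemma 6.2.** *If $u$ is a left term of order $\alpha$, then $(Q-Q_L)u$ is, up to $O(\varepsilon^N)$, a finite sum of left and right data terms of orders at least $\alpha$. Those of order $\alpha$ are decaying, and there are none if $u$ is decaying.*

*Proof.* The coefficients of $Q-Q_L$ are absolutely convergent series in the monomials $x^iy^k$, $i\ge0$, $k\ge1$. Split the profile of $u$ into finitely many exponential expressions and a profile whose rates exceed $N+1$.

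For the latter use $y^k=(\varepsilon/\delta)^ke^{kt}$. Each $k\le N$ gives a left term of order $\alpha+k$, and the rest is $O(\varepsilon^N)$.

For an exponential expression of rate $\sigma$ use
$$x^{\sigma+i}y^k=\begin{cases}\varepsilon^kx^{\sigma+i-k},&\sigma+i\ge k,\\ \varepsilon^{\sigma+i}y^{k-\sigma-i},&\sigma+i<k.\end{cases}$$
Summing over $i$ in the first case gives left terms of order $\alpha+k$. Summing over $k$ in the second, and writing $t=T-(T-t)$, gives decaying right terms of order $\alpha+\sigma+i$. The monomials with $\min(\sigma+i,k)>N$ contribute $O(\varepsilon^N)$. Order $\alpha$ occurs only for $\sigma=i=0$. ∎

*Proof of Lemma 5.2 for a conical neck.* Suppose a residual is, up to $O(\varepsilon^N)$, a sum of terms of orders at least $\alpha$. Subtract the solutions given by Lemma 6.1 for the terms of order $\alpha$. By Lemma 6.2 the new terms of order $\alpha$ are decaying, and a second subtraction removes them. The orders lie in $\mathbb G$, so finitely many steps make the residual $O(\varepsilon^N)$.

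Apply this procedure to three initial functions: the solutions of Lemma 5.4 for $Q_L$ and $Q_R$ with $f=0$ and boundary data $\psi_L$ and $\psi_R$, and the function $c_1+c_2t$. The sum of the results is $W$, and it satisfies a) and b).

The first two functions decay, so their corrections have positive orders. This gives c). The third solves $Q_*u=0$, so its corrections of order zero decay.

If both traces are constant, then c) gives $\psi_L,\psi_R=O(T^C|c|)$. On the segment $|t-T/2|\le1$ we then have $u=c_1+c_2t+O(\varepsilon^\gamma|c|)$ in $H^1$. Its norm there is at least a constant times $|c|/T$, which proves d). ∎

## 7. Expansions in a thin cell

**Boundary layers.** At either end of a thin cell the coefficients of (5.4) satisfy
$$|\partial_\varepsilon^k(\mathbf a,\rho w^2)|\le C_k(1+\tau)^k,\qquad0\le\tau\le\varepsilon^{-1/4},\tag{7.1}$$
and their limits at $\varepsilon=0$ satisfy the hypotheses of Lemma 5.4. There are three cases to check.

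* If $w$ is of order $\varepsilon^j$ at the end, $j\ge1$, the coefficients are smooth functions of $(\varepsilon^j\tau,s,\varepsilon)$, and $\rho w^2$ vanishes in the limit.
* At the left end of a neck with $q=0$ we have $x=(\delta^{-p}+p\tau)^{-1/p}$, $y=\varepsilon/x$ and $\rho w^2\le Cx(1+\tau)^{-2}$.
* At the right end of a neck with $p=0$ the roles of $x$ and $y$ are exchanged, and $\rho$ vanishes in the limit.

Let $\chi$ be a smooth cut-off function equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. Put $\chi_\varepsilon=\chi(\varepsilon^{1/4}\tau)$.

**Lemma 7.1.** *Let $\psi\in H^\perp$. Suppose that on $\tau\le\varepsilon^{-1/4}$ the data $f$ equal $\sum_{k<K}\varepsilon^kf^{(k)}+O(\varepsilon^K)$ in $L^2$, with $f^{(k)}\in Y_{8K}$. Then there is a function $u=\chi_\varepsilon\sum_{k<K}\varepsilon^ku_k(\tau,s)$ whose trace has $H^\perp$-part $\psi$ and whose residual, in the variables $(\tau,s)$, is $\chi_\varepsilon f+O(\varepsilon^K)$.*

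*Proof.* Let $Q^{(k)}$ be the Taylor coefficients of (5.4) in $\varepsilon$. By (7.1), for $k\ge1$ they map $X_\mu$ into $Y_{\mu-3k}$. Using Lemma 5.4, solve
$$Q^{(0)}u_k=f^{(k)}-\sum_{i=1}^kQ^{(i)}u_{k-i},$$
with boundary datum $\psi$ for $k=0$ and zero for $k>0$. Then $u_k\in X_{8K-3k}\subset X_{5K}$. The Taylor remainders contribute $O(\varepsilon^K)$ by (7.1), and the cut-off contributes $O(\varepsilon^{(5K-1)/4})$. ∎

Taking $f=0$ and $K$ large at each end, we obtain $W(\psi_L,\psi_R,0)$ with properties a)–c). This finishes the proof of Lemma 5.2 if there is a Dirichlet side. Suppose now that there is none.

**Reduction to an ordinary differential equation.** Put
$$J=wa_{11}u_t+a_{12}u_s,\qquad F=a_{12}u_t+a_{22}u_s/w,$$
$$R=F+\int_0^s(J_t+\lambda w\rho u)\,ds,\qquad G=\int_0^1(J_t+\lambda w\rho u)\,ds.$$
For $\varphi$ vanishing at the ends, integration by parts gives
$$Q(u,\varphi)=\iint\big(R\varphi_s-G(\varphi+s\varphi_s)\big)\,ds\,dt.\tag{7.2}$$

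We seek $u$ in the form
$$u=Z_1+w\,A\cdot Z,\qquad Z_1'=Z_2,\quad Z_2'=B\cdot Z,\tag{7.3}$$
where $Z=(Z_1(t),Z_2(t))$. The rows $A,B$ are to be polynomial in $\lambda$ and as regular as $\mathbf a$, and $B$ is independent of $s$. Since $w_t/w$ is constant, $R$ and $G/w$ are linear in $Z$ with regular coefficients.

We claim that for every $\nu$ one can make $R$ divisible by $w^\nu$ and $G$ divisible by $w^{\nu+1}$. For $\nu=0$ take $A=B=0$. The inductive step has two parts.

First, adding $w^\nu\tilde A$ to $A$ changes $R$ by $w^\nu a_{22}\tilde A_s\cdot Z$ modulo $w^{\nu+1}$, and changes $G$ by a multiple of $w^{\nu+1}$. Choose $\tilde A$ so that $w^{\nu+1}$ divides $R$. Now $w$ divides $F$, so
$$J\equiv w\,(a_{11}-a_{12}^2/a_{22})Z_2\pmod{w^2}.$$

Second, adding $w^\nu\tilde B$ to $B$ changes $R$ by a multiple of $w^{\nu+1}$. Modulo $w^{\nu+2}$, it changes $G$ by
$$w^{\nu+1}\,\tilde B\cdot Z\int_0^1(a_{11}-a_{12}^2/a_{22})\,ds .$$
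This integral and $a_{22}$ do not vanish, even for complex $x,y$ when $\delta$ is small. So $\tilde B$ can be chosen to make $G$ divisible by $w^{\nu+2}$, and the claim follows.

For $\nu\ge1$ we have $B=B^0+O(w)$ with $B^0$ independent of $\nu$. In a neck the equation at $x=y=0$ is $Z_2'=(p-q)Z_2$.

*Proof of Lemma 5.2 for a thin cell.* Let $\Phi(t)$ be the fundamental matrix of (7.3) with $\Phi(0)=I$, and take $Z=\Phi c$. The integral $\int w\,dt$ is bounded, so Gronwall's inequality gives
$$|\Phi^{\pm1}(t)|\le C_\nu e^{Ct},\tag{7.4}$$
with $C$ independent of $\nu$.

In a channel $\Phi$ is smooth in $(t,\varepsilon)$, so (7.3) is admissible on the collars. Its residual is $O(\varepsilon^\nu)$ by (7.2).

In a neck we may assume $p\ge1$, exchanging the ends if necessary. The system is $2\pi i$-periodic in complex $t$. The matrix $\Phi(2\pi i)$ is holomorphic in $\varepsilon$ near zero. At $\varepsilon=0$ it is a monodromy matrix of a Fuchsian system in $x$ with the integer exponents $0$ and $q-p$, hence it is unipotent. Thus $\Phi(2\pi i)=e^{2\pi iL}$, where $L(\lambda,\varepsilon)$ is holomorphic and $L(\lambda,0)$ is nilpotent.

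The matrix $\Phi e^{-tL}$ is a single-valued holomorphic function of $(x,y)$ for $x\ne0$ and small $|xy|$. It grows at most like a power of $1/|x|$. Therefore
$$\Phi=x^{-m}\,\Psi(x,y,\lambda)\,e^{tL(\lambda,\varepsilon)}$$
with $\Psi$ holomorphic. Duhamel's series about the nilpotent matrix $L(\lambda,0)$ expands $e^{TL}$ in powers of $\varepsilon$ with coefficients polynomial in $T$. So (7.3) is admissible on both collars, and it is $O(\varepsilon^{-C})$ by (7.4).

If $q\ge1$, then $w\le C\varepsilon$ and the residual is $O(\varepsilon^{\nu-C})$.

If $q=0$, let $f$ be the residual (7.2), written as data in the variable $\tau$ of the left end. For fixed $\tau$ it is holomorphic in the disc $|\varepsilon|\le\delta x$. Estimate (7.4) persists there, so $|f|\le C_\nu x^{\nu-C}$. By Cauchy's estimates its $k$-th Taylor coefficient is $O(x^{\nu-C-k})$, and the remainder of order $K$ is $O(\varepsilon^Kx^{\nu-C-K})$ for $\tau\le\varepsilon^{-1/4}$. Since $x\asymp(1+\tau)^{-1/p}$, Lemma 7.1 applies when $\nu$ is large. Subtract the function it gives for $\psi=0$. The remaining residual is $(1-\chi_\varepsilon)f+O(\varepsilon^K)$, and this is $O(\varepsilon^N)$ for large $K$ and $\nu$.

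We have now defined $W(0,0,c)$ with properties a) and b). On a segment of fixed length in the middle of the cell, all boundary layers vanish and $w=o(1)$. There $(u,u_t)=Z+o(|Z|)$, and d) follows from (7.4). ∎

## 8. Proof of Theorem 1.1

**Reduction to a matrix.** Fix $M$ and $\Lambda$. Let $\mathcal H$ be the sum of the $H^1$-spaces of the cores, with their Dirichlet conditions, and of the spaces $H$ of those ends that do not lie on a core. A common end is counted once. This Hilbert space does not depend on $\varepsilon$. Let $|v|_0$ be the $L^2$-norm of $v\in\mathcal H$ over the cores and all the ends. The form $|v|_0^2$ is compact on $\mathcal H$.

Let $\mathcal Q$ be the sum of the forms $Q$ of the cores and the forms $\mathcal N$ of the long cells. It is $O(1)$, and it is admissible by Proposition 5.3. Inequality (5.2) and the trace theorem on the collars give
$$\operatorname{Re}\mathcal Q(v,\bar v)\ge c\|v\|_{\mathcal H}^2-C|v|_0^2 .$$

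Let $\mathcal H_0$ be spanned by sufficiently many leading eigenvectors of $|\cdot|_0^2$. Then $\mathcal Q$ is uniformly coercive on $\mathcal H_0^\perp$. By Lemma 5.1a), its Schur complement $S(\lambda,\varepsilon)$ on the finite-dimensional space $\mathcal H_0$ is admissible.

Let $\lambda$ be real. Then $S(\lambda)[v]$ is the minimum of $Q(u,u)$ over the functions $u$ on $\Omega_\varepsilon^M$ whose data in $\mathcal H$ have component $v$ in $\mathcal H_0$. On functions with $v=0$ the form $Q$ is positive definite. Hence
$$\lambda_k^M<\lambda\iff S(\lambda)\text{ has at least }k\text{ negative eigenvalues}.\tag{8.1}$$

The minimizer satisfies $\|u\|_{H^1(\Omega^M_\varepsilon)}\le C|v|_0$. The spaces $\mathcal H_0$ and $\mathcal H_0^\perp$ are also orthogonal for $|\cdot|_0$. The multiplicative trace inequality on the collars therefore gives
$$|v|_0^2\le\varepsilon^{-C}\|u\|_{L^2(\Omega^M_\varepsilon)}\|u\|_{H^1(\Omega^M_\varepsilon)} .$$
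So $\|u\|^2_{L^2}\ge\varepsilon^{C_1}|v|^2_0$ for some $C_1=C_1(M)$. Using $u$ as a test function at $\lambda+h$, we obtain
$$S(\lambda+h)\le S(\lambda)-h\varepsilon^{C_1}I,\qquad h>0.\tag{8.2}$$

**Proof of a).** Given $N$, choose a real symmetric finite sum $S_N$ of the form (5.1) with $S-S_N=O(\varepsilon^{N+C_1+1})$ on $[-1,\Lambda]$. Let $\mu(\varepsilon)$ be the infimum of those $\lambda\in[-1,\Lambda]$ at which $S_N$ has at least $k$ negative eigenvalues. Put $\mu=\Lambda$ if there are none. By (8.1) and (8.2) with $h=\varepsilon^N$,
$$|\mu-\min(\lambda_k^M,\Lambda)|\le\varepsilon^N .$$

The definition of $\mu$ is a first-order formula in $\ell$ and finitely many numbers $\varepsilon^\alpha$. Apart from polynomials, it involves only analytic functions on a compact rectangle. Thus $\mu$ is a subanalytic function of these numbers, and it has an expansion (1.2) by Lemma 2.1.

Now let $M$ and $N$ increase. By Lemma 4.1, $\min(\lambda_k,\Lambda)$ is approximated to any power of $\varepsilon$ by functions having such expansions. A nonzero term $\varepsilon^\alpha c(\ell)$ is not $O(\varepsilon^{\alpha'})$ for any $\alpha'>\alpha$. These expansions therefore stabilize term by term, and $\min(\lambda_k,\Lambda)$ has an expansion (1.2). Being bounded, it has a limit.

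By (1.1) we can take $\Lambda>\liminf\lambda_k$. The limit is then less than $\Lambda$, so $\lambda_k=\min(\lambda_k,\Lambda)$ for small $\varepsilon$. This proves a).

**Proof of b).** The domain is connected and has diameter $\asymp1$. For small $\delta$ it is therefore not covered by the discs cut out at the first stage of Step 2 in Section 3. So it contains a core or a channel with $b=0$, on which $\rho\ge c$. There we take $k$ fixed test functions with disjoint supports away from the ends, depending only on $t$ in the case of a channel. Their Rayleigh quotients are bounded, which gives (1.1).

Finally, fix $M$. Each cell satisfies the Poincaré and trace inequalities with constants $O(\varepsilon^{-C})$. So does each deleted part of a tip, by the argument for (4.2). Comparing mean values across common ends gives $\lambda_2\ge\varepsilon^C$. Hence the series for $\lambda_k$, $k\ge2$, is not zero. ∎

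## 9. Concluding remarks

Logarithms and irrational exponents cannot be avoided in (1.2). A small Dirichlet hole produces a series in $\ell$, and rounding a corner of angle $\theta$ produces powers of $\varepsilon^{\pi/\theta}$ [4], [5]. Positive powers of $\ln\varepsilon$ occur for slits [2].

Subanalyticity cannot be replaced by smoothness. The function $\omega(\varepsilon)=\exp\big(-(2+\sin\varepsilon^{-1})/\varepsilon\big)$ is smooth up to $\varepsilon=0$. By the classical formula for a small hole [4], the first Dirichlet eigenvalue of the annulus $\omega<|z|<1$ exceeds its limit by $(C+o(1))\,\varepsilon/(2+\sin\varepsilon^{-1})$. This has no expansion of the form (1.2).

Theorem 1.1 establishes the existence and the form of the series. It does not assert convergence in $\varepsilon$, and explicit coefficients such as those of [1] still require a computation for the geometry at hand. The proof does not cover the case in which (1.1) fails. This happens in thin domains with the Dirichlet condition, where the eigenfunctions develop scales that the boundary does not have [16]. Robin conditions and higher dimensions are not covered either.
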